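\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title{\bf Minimal growth of measurable entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
B. Weiss asked how slowly a non-constant random entire function $F$ can grow if its distribution is invariant under all translations. We answer by an integral test: for non-decreasing $\Phi$, the bound $\log\log M_F(R)=O(\Phi(\log R))$ is possible if and only if $\int^\infty t\,dt/\Phi(t)<\infty$. In that case it is attained over every free probability preserving action of $\C^d$, by frequently universal functions. For arbitrary free actions of $\C$, the critical power of $\log R$ was only known to lie between $2$ and $3$.
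\end{abstract}

\section{Introduction and main results}

Let $H(\C^d)$ be the space of entire functions of $d$ variables with the topology of locally uniform convergence. We write $T_wf:=f(\cdot+w)$ and $M_f(R):=\max_{|z|\le R}|f(z)|$. Lebesgue measure is denoted by $|\cdot|$, and $\Delta(w,R)$ is the open ball with centre $w$ and radius $R$. The \textbf{lower density} of a measurable set $A\subset\C^d$ is
\[
\liminf_{R\to\infty}\frac{|A\cap\Delta(0,R)|}{|\Delta(0,R)|},
\]
and we speak of the density of $A$ if the limit exists. A function $f$ is \textbf{universal} if its translates are dense in $H(\C^d)$. We call it \textbf{frequently universal} if $\{w\in\C^d:T_wf\in U\}$ has positive lower density for every non-empty open $U\subset H(\C^d)$. The first notion goes back to G. D. Birkhoff \cite{birkhoff}. The second is the version, for the whole translation group, of the frequent hypercyclicity of F. Bayart and S. Grivaux \cite{bg}.

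A Borel probability measure on $H(\C^d)$ is \textbf{invariant} if every $T_w$ preserves it. By an \textbf{action} we mean a measure preserving Borel action $(w,x)\mapsto\tau_wx$ of $\C^d$ on a standard probability space $(X,\mu)$. It is \textbf{free} if almost all stabilisers are trivial. A \textbf{measurable entire function} over an action is a Borel map $x\mapsto F_x\in H(\C^d)$, defined on an invariant set of full measure, such that
\[
F_{\tau_wx}=T_wF_x\qquad(w\in\C^d).
\]
Its distribution is an invariant measure.

For the single translation $T_1$ on $H(\C)$, frequent recurrence is compatible with every positive exponential type, but not with type zero (cf. \cite{bbg}). H.-P. Beise \cite{beise} refined this by locating the directions in which the growth has to occur. For the whole group, much faster growth is needed. B. Weiss \cite{weiss} proved that every free action of $\C$ carries a non-constant measurable entire function, and he asked for the minimal growth of such functions. L. Buhovsky, A. Gl\"ucksam, A. Logunov and M. Sodin \cite{bgls} showed that, for every invariant measure on $H(\C)$, almost every non-constant $F$ satisfies
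\[
\frac{\log\log M_F(R)}{\log^{2-\eps}R}\to\infty\qquad(\eps>0).
\]
They also constructed one particular invariant measure, carried by non-constant functions, for which $\log\log M_F(R)=o(\log^{2+\eps}R)$. In Weiss' setting of an arbitrary free action, Gl\"ucksam \cite{g1} obtained the upper bound $\log^{3+\eps}R$. This left open whether some actions force an exponent larger than $2$. Later she gave bounds of order $\log^2R$ for subharmonic functions that oscillate in all but a small proportion of the unit squares \cite{g2}. Gl\"ucksam and Weiss \cite{gw} constructed invariant measures carried by universal functions, answering a question of T.-C. Dinh and N. Sibony, and extended Weiss' construction to several variables. To our knowledge, these are the best results available.

We close both gaps and show that the minimal growth depends neither on the action nor on the dimension. Throughout, $\Phi:[1,\infty)\to(0,\infty)$ is an arbitrary non-decreasing function and
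\[
I(\Phi):=\int_1^\infty\frac{t}{\Phi(t)}\,dt .
\]

\begin{theorem}\label{lower}
Let $\lambda$ be an invariant measure on $H(\C^d)$. Then $\lambda$-almost every non-constant $F$ satisfies
\begin{equation}\label{limit}
\lim_{R\to\infty}\frac{\log\log M_F(R)}{\log^2R}=\infty .
\end{equation}
If $I(\Phi)=\infty$, then $\lambda$-almost every non-constant $F$ also satisfies
\begin{equation}\label{limsup}
\limsup_{R\to\infty}\frac{\log\log M_F(R)}{\Phi(\log R)}=\infty .
\end{equation}
\end{theorem}

\begin{theorem}\label{upper}
Let $I(\Phi)<\infty$. Then every free action of $\C^d$ carries a measurable entire function such that, for almost every $x$, the function $F_x$ is frequently universal and
\[
\log\log M_{F_x}(R)=o\bigl(\Phi(\log R)\bigr)\qquad(R\to\infty).
\]
\end{theorem}

\begin{remark}
Thus a given free action carries an almost surely non-constant measurable entire function with $\log\log M_{F_x}(R)=O(\Phi(\log R))$ if and only if $I(\Phi)<\infty$. For example, the bound
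\[
\log\log M_{F_x}(R)=O\bigl(\log^2R\,(\log\log R)^p\bigr)
\]
can be achieved over every free action if $p>1$, and over none if $p\le1$. Requiring frequent universality does not change the answer.
\end{remark}

By \eqref{limit}, the next result shows that an individual frequently universal function can grow more slowly than a typical function of any invariant measure that vanishes on the constants.

\begin{theorem}\label{single}
Every frequently universal $f\in H(\C)$ satisfies
\[
\liminf_{R\to\infty}\frac{\log\log M_f(R)}{\log^2R}>0,
\]
and there is a frequently universal $f\in H(\C)$ with $\log\log M_f(R)=O(\log^2R)$.
\end{theorem}

Our arguments loosely resemble the scheme of \cite{beise}. There, the returns of an orbit to a neighbourhood of the function $z$ give a set of zeros of positive density. Carleman's formula then adds up the effect of this set over all scales below $R$. In the opposite direction, translates of rapidly decaying blocks are superposed. We work with planar densities. Zeros alone cannot give more than order two here, as the Weierstrass $\sigma$-function shows. We use the sets on which the returning function is bounded, and add up their effect over dyadic annuli.

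Several ideas are borrowed as follows. The use of the mean value inequality on such sets, and of a hierarchy of thin corridors, comes from \cite{bgls}. A counting of scales related to ours, based on a technique of Jones and Makarov, appears in \cite{g2}. Combining towers with Runge approximation is Weiss' method \cite{weiss}, made quantitative in \cite{g1}. Two points are new. In the lower bound, different scales draw on a single probability distribution, which produces a convergent series. In the construction, each tower is cut along a fresh grid much finer than the preceding tower, so that the towers need be neither nested nor aligned.

\section{Further results and proofs}

A \textbf{cube} $Q\subset\C^d$ is a product of $2d$ intervals $[a,a+s)$ in the real coordinates, all of the same length $s=s(Q)$. We put $K(r):=[-r,r]^{2d}\subset\C^d$. From ergodic theory we need the theorem of Wiener \cite{wiener} and Lind's version of the Rokhlin lemma \cite{lind}.

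\begin{theorem}[Wiener, Lind]\label{erg}
Consider an action of $\C^d$ on $(X,\mu)$.
\begin{enumerate}
\item[(1)] Let $A\subset X$ be a Borel set. For almost every $x$, the set $\{w:\tau_wx\in A\}$ has a density. This density is the conditional expectation of $\mathbf 1_A$ with respect to the invariant sets.
\item[(2)] Let the action be free, let $Q$ be a cube and $\delta>0$. Then there is a Borel set $B\subset X$ such that $(w,b)\mapsto\tau_wb$ is injective on $Q\times B$ and its image, called a tower, has measure greater than $1-\delta$. In these coordinates, $\mu$ is the product of Lebesgue measure on $Q$ and a finite measure on $B$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{positive}
For almost every $x$, the set $\{w:\tau_wx\in A\}$ is either a null set or has positive density. Indeed, the set $X'$ of those $x$ for which the lower density vanishes is invariant, so $\mu(A\cap X')=0$ by (1). By Fubini's theorem, $\{w:\tau_wx\in A\}$ is a null set for almost every $x\in X'$.
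\end{remark}

All our lower bounds follow from one deterministic estimate. Given $N\in\N$ and $\Lambda\ge1$, we define for $N\le n<2N$ and $t\in[1,\infty]$
\[
\psi_n(t):=\begin{cases}1/t&\text{if }2^{n-1}/\Lambda<t\le2^{2N+1},\\0&\text{otherwise.}\end{cases}
\]
For a measurable $\rho:\C\to[1,\infty]$ we put
\[
V(\rho):=\sum_{n=N}^{2N-1}2^{-n}\int_{2^n<|z|<2^{n+1}}\psi_n(\rho(z))\,dA(z),
\]
where $dA$ is area measure. The $n$-th annulus has area $3\pi4^n$. Summing a geometric series over $2^n<2\Lambda t$ gives
\begin{equation}\label{budget}
\sum_{n=N}^{2N-1}2^{-n}\,3\pi4^n\,\psi_n(t)\le12\pi\Lambda\,\mathbf 1_{(2^{N-1}/\Lambda,\,2^{2N+1}]}(t).
\end{equation}

\begin{theorem}\label{estimate}
Let $f\in H(\C)$ with $M_f(2^N)\ge e$, and let $0<\gamma\le1$. Let $G\subset\C$ be a closed set containing $0$ such that
\[
|\{z\in\Delta(g,s):|f(z)|\le1\}|\ge\gamma\pi s^2\qquad(g\in G,\ 1\le s\le4^N).
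\]
Put $\rho(z):=1+\dist(z,G)$. If $V(\rho)\le N/4$, then
\[
\log\log M_f(2^{2N+1})\ge\gamma\Lambda N/64 .
\]
\end{theorem}

The constructions rest on a quantitative form of Runge's theorem. For a cube $Q$ and $D\ge1$, let $\Pol(Q,D)$ be the set of polynomials $p$ with
\[
\deg p\le D\qquad\text{and}\qquad\sup_Q|p|\le e^D .
\]
The $2d$ \textbf{midplanes} of $Q$, that is, the real hyperplanes through its centre parallel to its faces, divide it into $4^d$ \textbf{children}. A \textbf{dyadic partition} of depth at most $n$ is obtained by dividing $Q$, then some of its children, and so on, for at most $n$ generations. The final pieces are called \textbf{cells}.

Let $0<\eps\le1/2$. The \textbf{wall} of a cube $Q'$ consists of the points of $Q'$ at distance less than $\eps\,s(Q')$ from one of its midplanes. Its measure is at most $4d\eps|Q'|$. We denote by $W$ the union of the walls of all cubes that have been divided. Hence
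\begin{equation}\label{walls}
|W|\le4d\eps n\,|Q| .
\end{equation}
A cell is \textbf{clear} if $W$ does not meet the concentric cube of half the side length. The midplanes of divided cubes do not cut the interior of any cell contained in them. Therefore
\begin{equation}\label{clear}
|W\cap q|\ge|q|/4\quad\text{for every cell $q$ that is not clear.}
\end{equation}

\begin{theorem}\label{glue}
There is a constant $C=C(d)\ge1$ with the following property. Let a dyadic partition of $Q$ of depth at most $n$ be given, and let $0<\eps\le1/2$ and $D\ge1$. Then there are polynomials $h_q$, indexed by the cells, such that for every choice of $p_q\in\Pol(q,D)$ the polynomial $P:=\sum_qh_qp_q$ satisfies
\[
P\in\Pol\bigl(Q,De^{Cn/\eps}\bigr)\qquad\text{and}\qquad|P-p_q|\le2e^{-D}\ \text{ on }q\setminus W\text{ for all }q .
\]
\end{theorem}

\begin{remark}
To keep $W$ below a proportion $\eta$ of $Q$, one takes $\eps$ of order $\eta/n$. Then $\log D$ increases by a quantity of order $n^2/\eta$. This is the origin of the square in our results, and $I(\Phi)<\infty$ will express that the losses $\eta$ can be made summable.
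\end{remark}

\begin{proof}[Proof of Theorem \ref{estimate}]
Put $u:=\log^+|f|$, $m(r):=\max_{|z|=r}u(z)$ and $\rho^*(r):=\max_{|z|=r}\rho(z)$. Then $m$ is non-decreasing and $m(2^N)\ge1$. Fix $n$ with $N\le n<2N$, let $h:=2^n/\Lambda$, and consider the compact set
\[
A_n:=\{r\in[2^n,2^{n+1}]:\rho^*(r)\le h\}.
\]

Suppose first that $A_n$ has length less than $2^{n-1}$. Let $r\in[2^n,2^{n+1}]\setminus A_n$ and $t:=\rho^*(r)$. Since $0\in G$, we have $h<t\le1+r\le2r$. Take the arc of $\{|z|=r\}$ of length $t$ centred at a point where $\rho=t$. As $\rho$ is $1$-Lipschitz, $t/2\le\rho\le t$ on this arc, and so $\psi_n(\rho)\ge1/t$ there. The integral of $\psi_n(\rho)$ over the circle is thus at least $1$, and the $n$-th summand of $V(\rho)$ is at least $1/2$. Since $V(\rho)\le N/4$, this case occurs for at most $N/2$ values of $n$.

Now suppose that $A_n$ has length at least $2^{n-1}$. For $r\in A_n$ choose $z$ with $|z|=r$ and $u(z)=m(r)$. Put $t:=\rho(z)$, so that $1\le t\le h\le4^N$. If $g\in G$ is nearest to $z$, then $\Delta(g,t)\subset\Delta(z,2t)$. Hence $u$ vanishes on a proportion at least $\gamma/4$ of $\Delta(z,2t)$. The mean value inequality gives $m(r)\le(1-\gamma/4)\,m(r+2h)$, and therefore
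\[
\log m(r+2h)-\log m(r)\ge\gamma/4\qquad(r\in A_n).
\]
Let $r_1:=\min A_n$ and $r_{i+1}:=\min(A_n\cap[r_i+2h,\infty))$ as long as this set is non-empty. The intervals $[r_i,r_i+2h)$ are disjoint, lie in $[2^n,2^{n+2}]$ and cover $A_n$. So there are at least $\Lambda/4$ of them, and
\[
\log m(2^{n+2})-\log m(2^n)\ge\gamma\Lambda/16 .
\]
This holds for at least $N/2$ values of $n$. For the other values the left side is non-negative. Summing over $n$ yields $2\log m(2^{2N+1})\ge\gamma\Lambda N/32$.
\end{proof}

For Theorem \ref{glue} we need a polynomial cut-off. We use the classical entire function $E$ for which there is a constant $c_0>0$ with
\[
|E(z)|\le c_0\ \text{ outside }\Pi,\qquad|E(z)-\exp(e^z)|\le c_0\ \text{ in }\Pi,
\]
where $\Pi:=\{z:\Rea z>0,\ |\Ima z|<\pi\}$ (cf. \cite[Part III, Problems 158--160]{ps}). It enters through the familiar device of a quenching factor in a Cauchy integral.

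\begin{lemma}\label{cutoff}
There is an absolute constant $c$ such that, for all $0<\eps\le1/2$ and $m\ge1$, some polynomial $\chi$ in one variable satisfies
\[
\deg\chi\le me^{c/\eps},\qquad\max_{|z|\le1}|\chi(z)|\le\exp(me^{c/\eps}),
\]
and $|\chi(z)-\mathbf 1_{\{\Rea z>0\}}|\le e^{-m}$ on $L:=\{z:|z|\le1,\ |\Rea z|\ge\eps\}$.
\end{lemma}

\begin{proof}
Fix $x_0>0$ with $\exp(e^{x_0})\ge3c_0$ and put
\[
\varphi_1(z):=c_0^{-1}E\Bigl(x_0+\frac\pi\eps(2-iz)\Bigr),\qquad\varphi_2(z):=z .
\]
The positively oriented boundary of $\{|\zeta|<2,\ \Rea\zeta>0\}$ consists of a segment $\Gamma_1$ and an arc $\Gamma_2$. For $\nu=1,2$ we have $|\varphi_\nu|\le1$ on $L$ and $|\varphi_\nu|\ge2$ on $\Gamma_\nu$. Also, $|\varphi_\nu(z)|\le\exp(e^{c_1/\eps})$ for $|z|\le3$. Here and below the $c_i$ are absolute constants. With $s:=\lceil(m+\log(4/\eps))/\log2\rceil$, define the entire function
\[
h(z):=\sum_{\nu=1}^2\frac1{2\pi i}\int_{\Gamma_\nu}\Bigl(1-\frac{\varphi_\nu(z)^s}{\varphi_\nu(\zeta)^s}\Bigr)\frac{d\zeta}{\zeta-z}.
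\]
The contour has length less than $4\pi$ and distance at least $\eps$ from $L$. By Cauchy's formula,
\[
|h(z)-\mathbf 1_{\{\Rea z>0\}}|\le2^{1-s}/\eps\le e^{-m}/2\qquad(z\in L).
\]
On $|z|=3$ we have $|\zeta-z|\ge1$, so $|h|\le e^b$ there, with $b:=me^{c_2/\eps}$. Let $\chi$ be the Taylor polynomial of $h$ of degree $\lceil b+m\rceil$. On the closed unit disc it differs from $h$ by at most $e^b\,3^{-(b+m)}/2\le e^{-m}/2$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{glue}]
We first treat a single division. After a translation and a dilation, $Q$ has centre $0$ and side $1$. Index the children $Q_\sigma$ by the signs $\sigma\in\{\pm1\}^{2d}$ of $(\Rea z_1,\dots,\Rea z_d,\Ima z_1,\dots,\Ima z_d)$, and let $p_\sigma\in\Pol(Q_\sigma,D)$.

The cube $Q_\sigma$ contains a ball of radius $1/4$, and $Q$ lies within distance $\frac34\sqrt{2d}$ of the centre of this ball. On each complex line through that centre we apply the maximum principle to $p_\sigma(\zeta)/\zeta^{\lfloor D\rfloor}$ outside the ball. This gives
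\[
\sup_Q|p_\sigma|\le e^{\kappa D},\qquad\kappa:=1+\log(3\sqrt{2d}).
\]
Take $\chi$ from Lemma \ref{cutoff} with $m:=(\kappa+1+\log(16^dd))D$, and put
\[
h_\sigma(z):=\prod_{k=1}^d\chi(\sigma_kz_k)\,\chi(-i\sigma_{d+k}z_k),\qquad P:=\sum_\sigma h_\sigma p_\sigma .
\]
On $Q\setminus W$, each factor is within $e^{-m}$ of the corresponding value $0$ or $1$. Hence $|h_\sigma-\mathbf 1_{Q_\sigma}|\le4^dd\,e^{-m}$ there, and
\[
|P-p_\sigma|\le16^dd\,e^{-m}e^{\kappa D}\le e^{-D}\qquad\text{on }Q_\sigma\setminus W .
\]
Moreover, $\deg P\le D+2dme^{c/\eps}$ and $\sup_Q|P|\le4^d\exp(\kappa D+2dme^{c/\eps})$. Thus $P\in\Pol(Q,AD)$ with $A:=e^{C/\eps}\ge2$, for a suitable $C=C(d)\ge1$.

In general we apply this step to all divided cubes, beginning with the smallest. At a cube of generation $i$, where $Q$ has generation $0$, we use it with $A^{n-i-1}D$ in place of $D$. This is admissible by induction, because $\Pol(Q',D)$ increases with $D$. The result lies in $\Pol(Q,A^nD)$ and has the stated form. At a point of $q\setminus W$ the errors add up to at most $\sum_{t\ge0}\exp(-2^tD)\le2e^{-D}$.
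\end{proof}

We are now ready for the theorems of Section 1.

\begin{proof}[Proof of Theorem \ref{lower}]
For each $k$, the distribution of the restriction of $F$ to the $k$-th coordinate axis is an invariant measure on $H(\C)$. The zero set of a non-zero entire function is a null set. By invariance and Fubini's theorem, the event $\{\partial_kF\not\equiv0,\ \partial_kF(0)=0\}$ therefore has probability zero. So almost every non-constant $F$ is non-constant on some axis, and we may assume that $d=1$.

For $a\in\N$ and $\gamma\in\{1,\frac12,\frac13,\dots\}$, let $G(F)$ be the set of all $g\in\C$ with
\[
|\{z\in\Delta(g,s):|F(z)|\le a\}|\ge\gamma\pi s^2\qquad\text{for all }s\ge1 .
\]
Let $\Omega_{a,\gamma}$ be the set of non-constant $F$ with $0\in G(F)$. If $a>|F(0)|$, then the proportion of $\Delta(0,s)$ on which $|F|\le a$ is positive and continuous in $s$. By Remark \ref{positive}, it almost surely has a positive limit as $s\to\infty$. Hence the countably many sets $\Omega_{a,\gamma}$ cover almost all non-constant functions, and we may fix $a$ and $\gamma$.

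By Fatou's lemma, $\{(F,g):g\in G(F)\}$ is closed in $H(\C)\times\C$. Consequently
\[
\rho_F(z):=1+\dist(z,G(F))\in[1,\infty]
\]
is lower semicontinuous in $(F,z)$. As $\rho_F(z)=\rho_{T_zF}(0)$, the distribution of $\rho_F(z)$ does not depend on $z$. From now on $N$ runs through the powers of two, and
\[
p_N:=\lambda\{F:2^{N/2-1}<\rho_F(0)\le2^{2N+1}\}.
\]
Each number lies in at most three of the intervals occurring here, so
\begin{equation}\label{sum}
\sum_Np_N\le3 .
\end{equation}
If $1\le\Lambda\le2^{N/2}$, then \eqref{budget} shows that the expectation of $V(\rho_F)$ is at most $12\pi\Lambda p_N$. Hence
\begin{equation}\label{markov}
\lambda\{F:V(\rho_F)>N/4\}\le48\pi\Lambda p_N/N .
\end{equation}

Let $b\ge1$ and take $\Lambda=bN$. By \eqref{sum}, \eqref{markov} and the Borel--Cantelli lemma, almost surely $V(\rho_F)\le N/4$ for all large $N$. For almost every $F\in\Omega_{a,\gamma}$, Theorem \ref{estimate} applied to $F/a$ now gives
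\[
\log\log M_F(2^{2N+1})\ge\gamma bN^2/64
\]
for all large $N$. If $2^{2N+1}\le R\le2^{4N+1}$, then $\log R\le5N$. So the lower limit of the quotient in \eqref{limit} is at least $\gamma b/1600$. Since $b$ is arbitrary, \eqref{limit} follows.

Suppose that \eqref{limsup} fails on a subset of $\Omega_{a,\gamma}$ of positive measure. Then there are $b,N_0$ and a set $\Omega\subset\Omega_{a,\gamma}$ with $\lambda(\Omega)>0$ such that
\[
M_F(2^N)\ge ea,\qquad\log\log M_F(2^{2N+1})\le b\,\Phi(3N)\qquad(F\in\Omega,\ N\ge N_0).
\]
Put $\Lambda_N:=65\,b\,\Phi(3N)/(\gamma N)$. By \eqref{limit}, $\Lambda_N\ge1$ for large $N$. For these $N$, Theorem \ref{estimate} with $\Lambda=\Lambda_N$ forces $V(\rho_F)>N/4$ on $\Omega$. Either $\Lambda_N>2^{N/2}$, or \eqref{markov} applies. In both cases
\[
\frac{\gamma}{65b}\,\frac{N^2}{\Phi(3N)}=\frac N{\Lambda_N}\le N2^{-N/2}+\frac{48\pi p_N}{\lambda(\Omega)} .
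\]
By \eqref{sum}, we get $\sum_j4^j/\Phi(3\cdot2^j)<\infty$. As $\Phi$ is non-decreasing, $I(\Phi)<\infty$.
\end{proof}

In the two remaining proofs, $(y_k)_{k\in\N}$ is a sequence of polynomials that is dense in $H(\C^d)$. Each of its tails is dense as well.

\begin{proof}[Proof of Theorem \ref{upper}]
\emph{Parameters.} Since $I(\Phi)<\infty$, the numbers $a_j:=4^j/\Phi(2^{j-2})$, $j\ge2$, are summable. Choose a summable sequence $(a_j')$ of positive numbers with $a_j/a_j'\to0$, and put
\[
\eta_j:=\sum_{l\ge j}2^{j-l}a_l' .
\]
Then $\sum\eta_j<\infty$, and $\eta_i\ge2^{i-j}a_j'$ for $i\le j$. Fix $j_0\ge2$ such that $\eta_j\le1/(96d)$ for $j\ge j_0$. Let
\[
\ell_j:=2^{2^j},\qquad Q_j:=[0,\ell_{j+2})^{2d},\qquad\eps_j:=2^{-j}\eta_j .
\]
For $j\ge j_0$ we divide $Q_j$ into cells of side $\ell_j$. This partition has depth $3\cdot2^j$. Let $W_j$ be the union of its walls for $\eps=\eps_j$. By \eqref{walls}, $|W_j|\le12d\eta_j|Q_j|\le|Q_j|/8$. By \eqref{clear}, at least half of the cells are clear. With $C$ from Theorem \ref{glue}, put
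\[
D_{j_0-1}:=1,\qquad D_j:=D_{j-1}\exp(3C4^j/\eta_j).
\]
Then $D_j\ge2D_{j-1}$, $D_j\ge\exp(4^j)$ and
\begin{equation}\label{Dj}
\log D_j\le\frac{3C}{a_j'}\sum_{i\le j}4^i2^{j-i}\le6C\,\frac{a_j}{a_j'}\,\Phi(2^{j-2})=o\bigl(\Phi(2^{j-2})\bigr).
\end{equation}

Put $\beta_j:=3\cdot2^{-j}+12d\eta_j+12d/\ell_{j-1}$, which is summable, and $\theta_k:=2^{-k^2}$. Choose $j_0<j_1<j_2<\dots$ so rapidly increasing that, for $k\ge1$ and $j=j_k$,
\begin{equation}\label{special}
\ell_j>4k,\qquad6e^{-D_{j-1}}<1/k,\qquad\sum_{i>j}\beta_i\le2^{-k}\theta_k .
\end{equation}
We also require that $Q_j$ has at least $1/\theta_k$ cells, and that $y_k(\cdot-c)\in\Pol(q,D_{j-1})$ for each cell $q$, where $c$ is its centre. The last condition holds for large $j$, because $\log\sup_{K(\ell_j)}|y_k|=O(2^j)$. For $j=j_k$, $k\ge1$, we \emph{mark} a set of clear cells that makes up exactly the proportion $\theta_k$ of $Q_j$. For the other $j$ no cell is marked.

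\emph{Construction.} For $j\ge j_0-1$, Theorem \ref{erg} provides a tower $X_j$ over $Q_j$ with base $B_j$ and $\mu(X_j)>1-2^{-j}$. We define polynomials $P_{j,b}\in\Pol(Q_j,D_j)$, depending in a Borel way on $b\in B_j$, and we write
\[
F^j_x:=P_{j,b}(w+\cdot)\qquad\text{for }x=\tau_wb\in X_j,\ w\in Q_j,\ b\in B_j .
\]
Start with $P_{j_0-1,b}:=0$. Let $j\ge j_0$ and $b\in B_j$, and let $q$ be a cell of $Q_j$ with centre $c$.
\begin{itemize}
\item If $j=j_k$ and $q$ is marked, put $p_q:=y_k(\cdot-c)$.
\item If $q$ is not marked and $\tau_cb=\tau_{w'}b'$ with $b'\in B_{j-1}$ and $w'-c+q\subset Q_{j-1}$, put $p_q:=P_{j-1,b'}(w'-c+\cdot)$. The pair $(w',b')$ is unique.
\item In all other cases, put $p_q:=0$.
\end{itemize}
Then $p_q\in\Pol(q,D_{j-1})$, and we let $P_{j,b}:=\sum_qh_qp_q$ as in Theorem \ref{glue}. The $h_q$ do not depend on $b$, so $P_{j,b}$ is Borel in $b$.

\emph{Convergence.} We call $x$ \emph{$j$-good} if the following conditions hold.
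\begin{enumerate}
\item[(i)] $x=\tau_wb\in X_j$, and $w+K(\ell_{j-1})\subset q\setminus W_j$ for some cell $q$.
\item[(ii)] This cell is not marked.
\item[(iii)] $x=\tau_vb'$ with $b'\in B_{j-1}$ and $v+K(\ell_j)\subset Q_{j-1}$.
\end{enumerate}
In this situation $\tau_cb=\tau_{v+c-w}b'$ and $v-w+q\subset Q_{j-1}$. So the second rule applies to $q$ with $w'=v+c-w$, and $p_q(w+\cdot)=F_x^{j-1}$. Hence
\begin{equation}\label{step}
|F_x^j-F_x^{j-1}|\le2e^{-D_{j-1}}\qquad\text{on }K(\ell_{j-1}).
\end{equation}

Recall that $\ell_j=\ell_{j-1}^2$. The proportion of $w\in Q_j$ for which $w+K(\ell_{j-1})$ leaves the cell of $w$ is at most $4d/\ell_{j-1}$. If this set stays in the cell but meets $W_j$, then $w$ lies in a divided cube, of side $s$ say, within distance $\eps_js+\ell_{j-1}$ of one of its midplanes. Summing over $s=2\ell_j,4\ell_j,\dots,\ell_{j+2}$, these $w$ make up a proportion at most $12d\eta_j+4d/\ell_{j-1}$. Finally, (iii) fails on a proportion at most $4d\ell_j/\ell_{j+1}=4d/\ell_j$ of $X_{j-1}$. Altogether,
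\begin{equation}\label{bad}
\mu\{x:x\text{ is not }j\text{-good}\}\le\begin{cases}\beta_j+\theta_k&\text{if }j=j_k,\ k\ge1,\\ \beta_j&\text{otherwise.}\end{cases}
\end{equation}
By the Borel--Cantelli lemma, almost every $x$ is $j$-good for all large $j$.

Let $X_\infty$ be the set of all $x$ with the following properties: $x\in X_j$ for all large $j$, the distance of its coordinate $w\in Q_j$ from $\partial Q_j$ tends to infinity, and $F_x:=\lim_jF_x^j$ exists in $H(\C^d)$. This is a Borel set, and it has full measure by (iii) and \eqref{step}. For $x\in X_\infty$ and $v\in\C^d$ we have $\tau_vx\in X_j$ and $F^j_{\tau_vx}=T_vF^j_x$ for all large $j$. Thus $X_\infty$ is invariant and $x\mapsto F_x$ is a measurable entire function.

\emph{Growth.} If $x$ is $i$-good for all $i>j$, then \eqref{step} gives
\begin{equation}\label{tail}
|F_x-F_x^j|\le4e^{-D_j}\qquad\text{on }K(\ell_j).
\end{equation}
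By (iii) at stage $j+1$, we also have $|F_x^j|\le e^{D_j}$ on $K(\ell_j)$. So $M_{F_x}(R)\le e^{2D_j}$ for $\ell_{j-1}\le R\le\ell_j$. In this range $\log R\ge2^{j-2}$. Since $\Phi(t)\to\infty$, the asserted bound follows from \eqref{Dj}.

\emph{Universality.} Let $H_k$ be the invariant Borel set of those $x\in X_\infty$ for which
\[
\max_{K(k)}|T_vF_x-y_k|<1/k\qquad\text{for some }v\in\C^d,
\]
and let $j=j_k$. Let $N_k$ be the set of points that fail to be $i$-good for some $i>j$. By \eqref{special}, \eqref{bad} and $\sum_{l>k}\theta_l\le2^{-k}\theta_k$, we have $\mu(N_k)\le2^{1-k}\theta_k$.

Suppose that $x=\tau_wb\in X_j\setminus N_k$ and that $w$ lies in a marked cell with centre $c$. This cell is clear, so $|P_{j,b}(c+\cdot)-y_k|\le2e^{-D_{j-1}}$ on $K(k)$. Moreover, $c-w+K(k)\subset K(\ell_j)$. Now \eqref{tail} and \eqref{special} show that $x\in H_k$, with $v=c-w$.

By invariance, $X_j\setminus H_k$ is the part of the tower that lies over $B_j\setminus H_k$. The marked cells make up the proportion $\theta_k$ of this part, and we have just seen that all their points belong to $N_k$. Therefore $\theta_k\,\mu(X_j\setminus H_k)\le2^{1-k}\theta_k$, and
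\[
\mu(X\setminus H_k)\le2^{1-k}+2^{-j_k}.
\]
Hence almost every $x$ lies in $H_k$ for all large $k$, and for these $x$ the function $F_x$ is universal. If $U$ runs through a countable base of non-empty open sets in $H(\C^d)$, then each set $\{w:T_wF_x\in U\}$ is open and non-empty. By Remark \ref{positive}, almost surely all these sets have positive density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{single}]
Let $f$ be frequently universal and $Z:=\{z:|f(z)|\le1\}$. The set $U:=\{h:|h(0)|<1,\ M_h(1)>e\}$ is an open neighbourhood of the function $3z$. Put $Y:=\{w:T_wf\in U\}\subset Z$. There is $\beta>0$ such that $|Y\cap\Delta(0,R)|\ge\beta\pi R^2$ for all large $R$. Let $\kappa$ be the overlap constant in Besicovitch's covering theorem for the plane, and let $\gamma:=\beta/(8\kappa)$. For a fixed large $R$, consider the closed set
\[
G:=\{g:|Z\cap\Delta(g,s)|\ge\gamma\pi s^2\text{ for all }1\le s\le R\}.
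\]
The set $(Y\cap\Delta(0,R))\setminus G$ can be covered by discs in $\Delta(0,2R)$ with overlap at most $\kappa$, in each of which $Z$ has proportion less than $\gamma$. So its area is at most $4\kappa\gamma\pi R^2$. Hence $Y':=Y\cap G\cap\Delta(0,R)$ has area at least $\beta\pi R^2/2$.

Let $N$ be the largest integer with $2^{2N+1}\le R$, and put $\Lambda:=\beta N/(384\pi)$. Then $\Lambda\ge1$ if $R$ is large. For $\rho:=1+\dist(\cdot,G)$, Fubini's theorem and \eqref{budget} give
\[
\int_{\Delta(0,R)}V\bigl(\rho(w+\cdot)\bigr)\,dA(w)\le12\pi\Lambda\cdot4\pi R^2 .
\]
So some $w\in Y'$ satisfies $V(\rho(w+\cdot))\le96\pi\Lambda/\beta=N/4$. Theorem \ref{estimate}, applied to $T_wf$ and $G-w$, yields
\[
\log\log M_f(2R)\ge\frac{\gamma\beta}{64\cdot384\pi}\,N^2 .
\]
This proves the first assertion.

For the construction, let $Q_n:=I_n\times I_n\subset\C$, where
\[
I_n:=\Bigl[-\frac{2^n}3,\frac{2^{n+1}}3\Bigr)\ \text{ for even }n,\qquad I_n:=\Bigl[-\frac{2^{n+1}}3,\frac{2^n}3\Bigr)\ \text{ for odd }n .
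\]
Then $Q_{n-1}$ is a child of $Q_n$, and the midlines of $Q_n$ have distance $2^n/6$ from the origin. For $n\ge4$, pick another child $Q_n'$ of $Q_n$. Let $S_n$ be a dyadic subsquare of $Q_n'$ of side $2^{n-3}$ at distance $2^{n-3}$ from $\partial Q_n'$. In $S_n$ choose disjoint dyadic subsquares $S_{n,k}$ of side $2^{n-3-k}$, $k\in\N$. Fix powers of two $s_k>4(k+1)$ and numbers $m_k\ge1$ with $y_k\in\Pol([-s_k/2,s_k/2)^2,m_k)$.

For each $k$ with $s_k\le2^{n-3-k}$ and $m_k\le n$, divide $S_{n,k}$ into cells $q$ of side $s_k$, and put $p_q:=y_k(\cdot-c)$, where $c$ is the centre of $q$. Divide the rest of $Q_n'$ into unit cells with $p_q:=0$. Theorem \ref{glue} with $D=n$ and $\eps=1/(64n)$ gives a polynomial
\[
g_n\in\Pol\bigl(Q_n',\,n\exp(64Cn^2)\bigr).
\]
Fix $k$. The walls of the squares contained in $S_{n,k}$ cover at most $1/16$ of it. The walls of its $k+2$ proper ancestors in $Q_n'$ cover a proportion at most $(k+2)4^{k+3}\eps$, which tends to $0$ as $n\to\infty$. By \eqref{clear}, for large $n$ at least half of the cells in $S_{n,k}$ are clear. The centres $c$ of these cells satisfy
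\begin{equation}\label{copies}
|T_cg_n-y_k|\le2e^{-n}\qquad\text{on }K(k+1).
\end{equation}

Put $D_n:=\exp(An^2)$, with $A$ so large that $g_n\in\Pol(Q_n',D_{n-1})$ and $D_{n-1}e^{100C}\le D_n$ for all $n\ge4$. Let $f_3:=0$. For $n\ge4$, apply Theorem \ref{glue} to the four children of $Q_n$, with $\eps=1/100$ and $D=D_{n-1}$. As data we take $f_{n-1}$ on $Q_{n-1}$, $g_n$ on $Q_n'$ and $0$ on the other two children. This gives $f_n\in\Pol(Q_n,D_n)$.

The square $K(2^n/7)$ lies in $Q_{n-1}$ and misses the wall of $Q_n$. Hence $f_n$ converges to an entire function $f$ with $|f|\le e^{D_n}+1$ on $K(2^n/7)$. In particular, $\log\log M_f(R)=O(\log^2R)$.

The square $S_n$ misses the wall of $Q_i$ for every $i\ge n$. For $i\le n+2$ this holds because $2^i/100<2^{n-3}$, and for $i\ge n+3$ because $Q_n\subset K(2^i/7)$. It follows that
\begin{equation}\label{survive}
|f-g_n|\le4e^{-D_{n-1}}\qquad\text{on }S_n .
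\end{equation}

Now let $U\subset H(\C)$ be open and non-empty. There are $k$ and $\delta_0>0$ such that $U$ contains every $h$ with $\max_{K(k)}|h-y_k|<\delta_0$. Choose $0<\delta<1$ with $\max_{K(k)}|T_vy_k-y_k|<\delta_0/2$ for $v\in K(\delta)$. By \eqref{copies} and \eqref{survive}, if $n$ is large, then $T_wf\in U$ whenever $w\in c+K(\delta)$ and $c$ is the centre of a clear cell in $S_{n,k}$. These squares are disjoint and lie in $\Delta(0,2^n)$, and there are at least $4^{n-3-k}/(2s_k^2)$ of them. So $\{w:T_wf\in U\}$ has positive lower density.
\end{proof}

\end{document}
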